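# A Spitzer–Baxter identity for ballistic annihilation, and the critical speed in the bullet problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the critical speed in the bullet problem with uniform speeds is positive. We also prove that ballistic annihilation has both a survival phase and an extinction phase for a broad class of continuous velocity laws. This gives smooth speed laws on (0,1) whose critical speed lies strictly between 0 and 1. The main tool is a Spitzer–Baxter identity with costs for annihilating particles.

## 1. Introduction

A gun fires one bullet per second, with i.i.d. speeds. Colliding bullets annihilate. The probability that the first bullet survives is nondecreasing in its speed. Let s_c be the infimum of the speeds at which this probability is positive. The *bullet problem*, which goes back to D. Wilson [W], is the conjecture that 0 < s_c < 1 for uniform speeds on (0,1); see [D, ST].

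**Previous results.**

- Dygert et al. [D] proved a phase transition for speeds uniform on a finite set.
- Haslegrave, Sidoravicius and Tournier [HST] solved the symmetric three-velocity model.
- Sidoravicius and Tournier [ST] proved extinction of slow bullets when the reciprocal speed has a symmetric law. This excludes uniform speeds.
- Broutin and Marckert [BM] found the law of the number of survivors among n bullets.
- Meisel [M] characterized s_c pathwise, and showed that infinitely many bullets survive for finitely supported laws.

To my knowledge, neither inequality in 0 < s_c < 1 was known for uniform speeds, and no atomless speed law was known for which the first bullet survives with positive probability.

**Theorem 1.**

(a) For uniform speeds on (0,1), s_c > 0. The distance travelled by a sufficiently slow first bullet has finite moments of all orders.

(b) There is a constant C₀ such that, for every U > C₀+1, the speed law on (0,1) with density proportional to 1/(s²+(1−Us)²) satisfies
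$$0<\frac1{U+C_0}\le s_c\le\frac1{U-C_0}<1 .$$

The densities in (b) are analytic and bounded above and below on [0,1]. **I do not prove s_c < 1 for the uniform law itself.**

Exchanging time and space turns the bullet process into *ballistic annihilation*. Particle i starts at i ∈ ℤ and moves with velocity v_i until it collides. The v_i are i.i.d. with law μ. Let S_t(w) be the probability that the system of particles 1,2,… does not meet the line x = ws during times s ≤ t. Equivalently, an extra particle started at 0 with velocity w is alive at time t. The function S_t(w) is nonincreasing in both variables.

For κ ≥ 1, let 𝓕_κ be the class of laws whose density f vanishes outside some interval J, bounded or not, and satisfies
$$f\le\kappa,\qquad \mu(|v|>\kappa)\le\tfrac1{100},\qquad f(v)\ge\kappa^{-1}e^{-\kappa\sqrt{|v|}}\quad(v\in J).$$
This class is closed under reflection.

**Theorem 2.** There are u_* and C, depending only on κ, such that for all μ ∈ 𝓕_κ and w ≥ u_*,
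$$S_t(w)=O(t^{-A})\ \text{ for every }A,\qquad S_\infty(-w)\ge1-C\,\mu((-\infty,-w)).$$

So both phases occur for Cauchy and Student velocities, for example. No symmetry or moment assumption is needed. Gaussian tails are too light for this proof.

**Method.** Bianchi, Cristadoro and Pozzoli [BCP] observed that the Spitzer–Baxter factorization of a control process can carry any additive cost, and used this to study ladder lengths. I apply that idea to annihilating particles. The control is the slope of a line that bounds a block of trajectories. The costs are the length of the block and the particles left alive in it.

The resulting identity (Theorem 5) expresses blocks through periodic systems. Section 4 shows that periodic systems rarely die out quickly. Section 5 uses this in an induction over time scales. The factorization is modelled on Spitzer's combinatorial lemma [Sp]. The renewal structure between living particles goes back to Piasecki [P].

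## 2. Conventions and locality

A *system* on an integer interval B consists of the particles of B alone. A *word* ω_n is the system on {0,…,n−1}. The *k-ring* is the system on ℤ obtained by repeating v₀,…,v_{k−1} periodically; its particles are counted per period.

Particle i has death time τ_i and is *alive at s* if τ_i > s. Its trajectory ends at τ_i. A system is *dead by t* if no particle is alive at t. Triple collisions have probability zero.

Living particles keep their order. We use two consequences freely.

- If a particle is alive at s, then up to time s the particles on either side of it evolve as on their own, and avoid its line.
- A block of consecutive particles that annihilate among themselves evolves as on its own. The particles between two collision partners form such a block.

Constants c, C > 0 depend only on κ unless stated otherwise.

Put h = 1/(4κ). Call a site *mobile* if |v_i| > κ. Call i *safe* if fewer than half of the sites are mobile in every finite interval with endpoint i. Every collision by time h involves a mobile particle. Hence a safe particle is alive at h in every system containing it, and has moved at most 1/4.

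An interval with no safe site is covered by intervals that are at least half mobile. A minimal subcover has overlap at most two, so its union is at least one quarter mobile. For a given interval of length g, this last event has probability at most 2^g·100^{−g/4}. Therefore
$$P(\text{a given interval of length }g\text{ has no safe site})\le Ce^{-cg}.\tag{1}$$
For k-periodic velocities with k ≥ 2g, the bound is Cke^{−cg}. To see this, split the union into intervals with lengths in [g,2g).

**Lemma 3 (locality).** Let 1 ≤ t ≤ n. Outside an event of probability Cne^{−cn/t}, the following holds for every interval B meeting [−1,1]: the systems on B and on B∩[−n,n] have the same trajectories inside [−n/2,n/2]×[0,t]. For k-periodic velocities with k ≥ 2n+1, the same holds with error Cke^{−cn/t}.

*Proof.* We may assume n/t is large. By (1), outside an event of the stated probability, every site x has a safe site on each side within distance h(n+|x|)/(1000t). Safe sites near ±0.9n show that the two systems agree in [−0.8n,0.8n] up to time h.

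A particle x with |x| > 0.8n that is alive at h has not passed the nearest safe particle on its inner side. Its inward speed is therefore at most (n+|x|)/(100t). So it never enters the trapezoid
$$\{(y,s):\ |y|\le0.8n-0.3ns/t,\ 0\le s\le t\}.$$
By convexity, no particle re-enters the trapezoid after leaving it. Thus nothing enters after time h, and the two evolutions agree inside it. ∎

By Borel–Cantelli, the lemma for finite B also constructs the infinite systems as limits of finite ones.

Our induction hypothesis, for u,T ≥ 1, is
$$H(u,T):\qquad S_t(u)\le t^{-100}\quad\text{for all }1\le t\le T\text{ and all }\mu\in\mathcal F_\kappa .$$

Let r_k(u) be the probability that the system on {1,…,k} dies completely without meeting the line x = us, with r₀ = 1. A safe particle in [1,uh−1] meets this line. So (1) gives
$$S_1(u)\le Ce^{-cu},\qquad r_k(u)\le Ce^{-c\min(k,u)}.\tag{2}$$
For k ≥ 4u², Lemma 3 gives r_k(u) ≤ S_{k^{1/3}}(u) + Ck·exp(−ck^{2/3}). Using (2) for k < 4u², we get
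$$H(u,T)\ \Longrightarrow\ \sum_{k\le T}r_k(u)\le C.\tag{3}$$

## 3. The Spitzer–Baxter identity

Fix a horizon 0 < t < ∞ and a direction w. Consider the line x = i+ws for 0 < s ≤ t. In a word or ring, site i is *left-clear* if all trajectories j < i lie strictly to the left of this line. It is *right-clear* if all trajectories j ≥ i lie strictly to its right. Site i is left-clear exactly when V(i) < w, where
$$V(i)=\max_{j<i}\Big(v_j-\frac{i-j}{\tau_j\wedge t}\Big),\qquad\max\emptyset=-\infty .$$

The *slope* of a word is φ_t(ω_n) = V(n). The slope of the k-ring is Φ_{k,t} = min_i V(i). Once a system is dead, these notions no longer depend on t.

**Lemma 4.** If i is left-clear but not right-clear, then some trajectory j ≥ i violates right-clearness of i and has j+1 left-clear.

*Proof.* If v_i ≤ w, take j = i. Otherwise let j > i be the first particle to reach the line. Then v_j < w. The particles i,…,j−1 are dead by that time, and stayed weakly to the left of j. So all trajectories up to j lie strictly to the left of x = j+1+ws. ∎

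For a measurable ψ: ℝ → [0,1], let Ψ_t be the product of ψ(v_j) over the particles alive at t.

**Theorem 5.** For any law μ with a density, 0 ≤ z < 1 and b ∈ (−∞,∞],
$$\sum_{n\ge0}z^nE\big[\Psi_t(\omega_n);\,\varphi_t(\omega_n)<b\big]
=\exp\Big(\sum_{k\ge1}\frac{z^k}{k}E\big[\Psi_t(k\text{-ring});\,\Phi_{k,t}<b\big]\Big).\tag{4}$$

*Proof.* Call a nonempty word a *face* if V(i) ≥ V(n) for 1 ≤ i ≤ n.

*Factorization.* Cut a word at the sites i ∈ {0,…,n} such that V(i) < V(l) for all l > i. Let i < i′ be consecutive cuts, and put w = V(i′) = min_{l>i}V(l). In direction w, site i is left-clear and no later site is. By Lemma 4, i is right-clear. Hence the pieces do not interact up to time t.

The particles left of i contribute less than w to V(l) for l > i. So V on (i,i′] can be computed within the piece. The pieces are therefore faces with strictly increasing slopes.

Conversely, by Lemma 4, a face of length n and slope φ lies in {φs < x ≤ n+φs} for 0 < s ≤ t. So faces concatenated in order of strictly increasing slope do not interact. Within each face, the earlier faces contribute less than its slope to V. The cuts are then exactly the junctions, and the factorization is a bijection.

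The slope of a nonempty word has no atoms, because it equals one of finitely many nonconstant affine functions of the velocities. The weight zⁿΨ_t is multiplicative over faces. The left side of (4) therefore equals
$$\exp\Big(\sum_{k\ge1}z^kE\big[\Psi_t(\omega_k);\ \omega_k\text{ is a face},\ \varphi_t<b\big]\Big).\tag{5}$$
Taking ψ = 1 and b = ∞ shows that P(ω_k is a face) = 1/k.

*Rings.* Suppose the rotation of ω_k starting at i is a face. Its periodic copies do not interact. So the ring has the same Ψ_t, and its function V is minimal at i, with value the slope of the face.

Almost surely, V takes distinct values on distinct residues mod k. Indeed, V(i) is determined by the endpoint of one trajectory, stopped at t. It is an affine function of the velocities of that particle or colliding pair, with coefficients summing to 1. Endpoints that are not translates of each other involve disjoint sets of velocities. Endpoints that are translates give V(i) = V(i′) only if i ≡ i′.

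So at most one rotation is a face. The expected number of such rotations is 1, so almost surely exactly one is. Averaging over rotations turns (5) into (4). ∎

As t → ∞, an even ring dies, and an odd ring keeps one particle. Call its velocity ζ_k. Taking b = ∞ and t → ∞ in (4) gives the following.

**Corollary 6.** In a word whose length is n with probability (1−z)zⁿ, the velocities of the survivors form a Poisson process with intensity Σ_{k odd}(z^k/k)P(ζ_k ∈ ·).

Counting the points recovers, for unit delays, the theorem of [BM]: the number of survivors has the law of the number of odd cycles of a uniform permutation. The odd cycles correspond to odd rings.

## 4. Rings rarely die quickly

This section and the next prove the inductive step.

**Proposition 7.** Fix an integer A ≥ 200. Let T = 4^m be large enough in terms of κ and A. Put L = log T and ℓ = log L. If 1 ≤ u ≤ L^{3/2} and H(u,T) holds, then for all μ ∈ 𝓕_κ,
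$$S_T(u+2D)\le T^{-A},\qquad\text{where }D=u/\ell^2 .$$

We work under these assumptions, and constants may now depend on A. Set
$$t_0=T^{1/2},\qquad\sigma=T^{1/10},\qquad n_0=\lceil T^{1/5}\rceil,\qquad p=50A^2 .$$
Call an event *negligible* if its probability is at most exp(−T^{1/20}).

Let E_i be the event that the system on {i+1,…,i+n₀} avoids the line x = i+us up to time σ. Lemma 3 and H(u,T) give
$$P(E_i)\le2T^{-10}.\tag{6}$$
Also by Lemma 3, outside a negligible event, E_i holds for every particle i ∈ [1,T²] with v_i > u that is alive at σ. This applies to the half-line system and to k-rings with T^{1/4} ≤ k ≤ T². Using reflection, such a ring satisfies
$$P(\text{some particle alive at }\sigma\text{ has }|v|>u)\le T^{-7}.\tag{7}$$

Let ρ_k(t) be the probability that the k-ring is dead by t. Let ρ′_k(t) be the probability that it has at most one particle alive at t. Both are nondecreasing in t.

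**Lemma 8 (parity).**

(a) For k ≥ t ≥ 1, ρ′_k(t) ≤ Ck²exp(−c√(k/t)). Also, the half-line system almost surely has infinitely many particles alive at t.

(b) Let t₀ ≤ t ≤ T, T^{1/4} ≤ k ≤ T², 1/L ≤ ε ≤ 1 and |a| ≤ u. Consider the event that the k-ring has at most one particle alive at t, and that all particles alive at εt satisfy |v−a| ≤ εu. Its probability is at most C·exp(−ck/(εut)) + 2T^{−7}.

*Proof.* For an integer x, let χ_x be the parity of the number of trajectories that cross the line x+½+as by time t. Suppose that, outside an exceptional event, χ_x equals a fixed function χ̃_x of (v_{x−n},…,v_{x+n}).

Put r = 2n+1 and q = ⌊k/(2r)⌋. We may assume q ≥ 1, since otherwise the bounds are trivial. For l = 1,…,q, the strip between the lines at (2l−1)r and 2lr initially contains an odd number of particles. Particles die in pairs. So if the strip is empty at time t, its two boundary parities differ.

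The 2q variables χ̃ are i.i.d., so each pair differs with probability at most ½. Apart from the exceptional event, the probability that at least q−1 strips are empty is at most q2^{1−q}.

(a) Take a = 0 and n = ⌈√(kt)⌉, and use Lemma 3. The same argument on the half-line shows that [k,2k] contains a particle at time t with probability tending to 1.

(b) Take n = ⌈10εut⌉. Compute χ̃_x from the system on [x−n,x+n], with two modifications:

- at time σ, delete particles with |v| > u or at distance more than n/2 from x;
- at time εt, delete particles with |v−a| > εu.

Up to time σ, Lemma 3 applies with negligible error. On the event in (b), and outside the event in (7), the velocity deletions would remove nothing from the ring. Speeds relative to the line are at most 2u during [σ,εt] and at most εu afterwards. So only particles within distance 3εut of the line at time σ matter. These lie within n/2 of x, so χ_x = χ̃_x. ∎

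Call a ring that dies completely *w-transparent* if some site is both left-clear and right-clear in direction w.

**Lemma 9.** Let 0 < ε < 1. Suppose a ring is dead by t, and all its particles alive at εt have |v| ≤ u. Then one of the following holds:

- their velocities all lie within εu/2 of some a ∈ [−u,u];
- the ring is w-transparent for all w in a subinterval of J∩[−u,u] of length η = ε³u/2.

*Proof.* For transparency it suffices to find one left-clear site and one right-clear site. Indeed, by periodicity there is a last left-clear site at or before the right-clear one. Lemma 4 forces it to be right-clear as well.

We may assume some particle is alive at εt. Let i < i′ be a pair that collides last, and put a = v_i > v_{i′}. No particle outlives this pair. So i is right-clear for every w < a, and i′+1 is left-clear for every w > a.

Suppose the first alternative fails. Among the particles alive at εt, choose j maximizing r = |v_j−a|τ_j. Then r > ε²ut/2, so ηt < εr and η < |v_j−a|.

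Assume v_j > a, and let w ∈ (a,a+η). We claim that j is right-clear. Up to time τ_j, the trajectory of j shields the line j+ws. Suppose j′ > j meets this line at a time s ∈ (τ_j,t]. In the frame moving with velocity a, particle j′ has travelled at least r−ηt during [τ_j,s]. Since τ_j > εs,
$$|v_{j'}-a|\,\tau_{j'}\ \ge\ (r-\eta t)\frac{s}{s-\tau_j}\ >\ r .$$
This contradicts maximality. So the ring is w-transparent.

If v_j < a, the mirror argument shows that j+1 is left-clear for w ∈ (a−η,a). In both cases the interval lies between a and v_j, hence in J∩[−u,u]. ∎

From now on ε = ℓ^{−5}, unless stated otherwise. Call a ring *wide* if it dies completely and its transparent directions in J∩[−u,u] have Lebesgue measure at least ε³u/2.

**Lemma 10.** Σ_{k≤T²} P(the k-ring is wide)/k ≤ Cℓ^{15}L^{3/4}.

*Proof.* Let z = 1−T^{−2}. A *w-strip* is a word of length n ≥ 0 that dies completely and lies in {ws < x < n+ws} for s > 0. Put
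$$Q(w)=\sum_{n\ge0}z^nP(\omega_n\text{ is a }w\text{-strip}).$$
Strips concatenate freely. They factor uniquely into indecomposable strips, at the sites that are clear on both sides. So Q = 1/(1−π), where π is the generating function of indecomposable strips.

By rotation invariance, the probability that the k-ring dies with exactly j ≥ 1 such sites is k/j times the probability that ω_k is a product of j indecomposable strips. Therefore
$$\sum_k\frac{z^k}{k}P(k\text{-ring is }w\text{-transparent})=\sum_{j\ge1}\frac{\pi(w)^j}{j}=\log Q(w).\tag{8}$$

If (v₁,…,v_{k−1}) is a v₀-strip, then particle 0 is the only survivor of the k-ring. By rotation invariance, this has probability at most 1/k. Hence
$$z\int Q\,d\mu\le\sum_k z^k/k=2L .$$
The lower bound on f and Jensen's inequality now give
$$\int_{J\cap[-u,u]}\log Q(w)\,dw\le2u\log\big(1+CLe^{\kappa\sqrt u}\big)\le CuL^{3/4}.$$
Integrate (8) over J∩[−u,u], and use z^k ≥ c for k ≤ T². ∎

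Let 𝒟 = {t₀,2t₀,…,T/2}, a set of m times. For t ∈ 𝒟 define the weight
$$g_t(n)=\Big(1+\frac n{Dt}\Big)^p,\qquad\text{so that}\quad g_t(n+n')\le g_t(n)g_t(n').$$
Let X_t be compound Poisson, with jumps of size k at rate ρ_k(2t)/k. Put Θ_t = E g_t(X_t).

**Lemma 11.** For all t ∈ 𝒟,
$$\Theta_t\sum_k\frac{g_t(k)\rho_k'(2t)}{k}\le L^2 .$$
Moreover, ∏_{t∈𝒟}Θ_t ≤ T^{1/2} and Σ_k ρ_k(T)/k ≤ 2L.

*Proof.* Let γ(t) = Σ_k (g_t(k)−1)ρ_k(2t)/k. We split the sum into three ranges.

*Large k: k > utℓ².* For k ≤ tL³, use (7) and Lemma 8(b) with ε = 1 and a = 0. They give ρ′_k(2t) ≤ Ce^{−ck/(ut)} + 3T^{−7}. For k > tL³, use Lemma 8(a). Uniformly in t,
$$\sum_{k>ut\ell^2}\frac{g_t(k)\rho'_k(2t)}k\le\ell^Ce^{-c\ell^2}+L^CT^{-7}+T^Ce^{-cL^{3/2}}=o(1).\tag{9}$$

*Small k: k < ut/ℓ³ = Dt/ℓ.* Here g_t(k)−1 ≤ Ck/(Dt). The contribution to γ(t) is at most C/ℓ.

*Middle k: ut/ℓ³ ≤ k ≤ utℓ².* Here g_t(k) ≤ ℓ^C and k/(εut) ≥ ℓ². Apply (7), Lemma 9, and Lemma 8(b) for a grid of C/ε values of a. This gives
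$$\rho_k(2t)\le P(k\text{-ring is wide})+C\ell^5\big(e^{-c\ell^2}+T^{-7}\big).$$

Each k is in the middle range for at most Cℓ values of t. So Lemma 10 yields
$$\sum_{t\in\mathcal D}\gamma(t)\le o(L)+\ell^CL^{3/4}=o(L).$$
Submultiplicativity gives Θ_t ≤ e^{γ(t)}, which proves the product bound.

Using ρ_k ≤ 1 in the middle range, we also have γ(t) ≤ ℓ^C. The first p cumulants of X_t/(Dt) are at most γ(t), so Θ_t ≤ ℓ^C. By (9) and ρ′_k ≤ 1, we have Σ_k g_t(k)ρ′_k(2t)/k ≤ CL. This proves the first bound.

Finally, (9) gives Σ_k ρ_k(T)/k ≤ log(uTℓ²)+2 ≤ 2L. ∎

## 5. Proof of Proposition 7

Work in the system on {1,2,…}. Call particle i *bad* if i < DT, v_i > u+D, and i is alive at t₀. Bad particles could shield the line x = (u+2D)s, so we first bound their number. Put j₀ = ⌈2AL/ℓ⌉.

**Lemma 12.** With probability at least 1−T^{−A−1}, there are at most Aj₀ bad particles.

*Proof.* Events E_i at mutual distances greater than n₀ are independent. By (6), the probability of A bad particles at such distances is at most (2DT^{−9})^A, plus a negligible term.

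Otherwise the bad particles are covered by fewer than A intervals [i,i+n₀] with i bad. Suppose there are more than Aj₀ of them. Then some bad i is followed, within distance n₀, by j₀ further particles alive at t₀. Take the first j₀ of these, with velocities b₁,…,b_{j₀}, and put b₀ = v_i. Since they keep their order,
$$b_l>b_{l'}-n_0/t_0\qquad(l>l').\tag{10}$$
In particular all b_l exceed u. Each block between two consecutive ones dies on its own. It also avoids the line of velocity u from its left neighbour. By (3), summing over the block lengths costs at most C^{j₀}.

To bound the probability of (10), divide ℝ into j₀ consecutive intervals of μ-mass 1/j₀. Each has length at least 1/(κj₀) > n₀/t₀. By (10), the index of the interval containing b_l is at most one below the running maximum of these indices. There are at most 4^{j₀} sequences of running maxima, hence at most 8^{j₀} index sequences. So this case has probability at most
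$$DT\,(8C/j_0)^{j_0}=T^{1-2A+o(1)} .\qquad∎$$

### The pointer

Call a particle *doomed* if it is annihilated by time T by a bad particle on its left. For t₀ ≤ s ≤ T, let N_s be the first particle alive at s that is neither bad nor doomed. It exists by Lemma 8(a), and it is nondecreasing in s.

Every living particle to the left of N_s is bad or doomed. So, up to time T, the particle N_s can die only by colliding with a particle on its right.

Let 𝓔 be the event that the system avoids x = (u+2D)s up to time T. Since N_s is not bad, on 𝓔 we have N_s ≥ Ds. Define
$$W=g_{t_0}(N_{t_0}-1)\prod_{t\in\mathcal D}g_t(N_{2t}-N_t).$$
On 𝓔, the ratios Z_t = N_t/(Dt) are at least 1, so
$$2Z_{2t}\le Z_t\Big(1+\frac{N_{2t}-N_t}{Dt}\Big).$$
Multiplying over t ∈ 𝒟, and using Dt₀ ≥ 1, gives
$$W\ge2^{mp}=T^{p/2}\qquad\text{on }\mathcal E.\tag{11}$$

Take a finite grid in [t₀,T] containing 𝒟∪{T}. Write s⁻ for the grid point preceding s. Let 𝒢 be the event that no cell (s⁻,s] contains two collisions involving particles of index at most N_T. Collision times are almost surely distinct, so P(𝒢) → 1 as the mesh tends to 0.

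For a grid point s > t₀, let q_s be the first particle at or after N_{s⁻} that is alive at s. Let q_{t₀} be the first particle alive at t₀. The particles of [q_s,N_s) alive at s are *skipped at s*. Each skipped particle is bad or doomed, and is skipped only once. So the total number ν of skips is at most twice the number of bad particles.

**Lemma 13.** For every grid, E[L^{−5ν}W; 𝒢] ≤ T³.

*Proof.* **Cutting into words.** On 𝒢, each block [N_{s⁻},q_s) annihilates within itself. Indeed, if it is nonempty, then N_{s⁻} collides to its right during the cell. All other particles of the block died earlier, between N_{s⁻} and q_s.

Let s < s′ be grid points with no skip strictly between them. Then [N_s,q_{s′}) is either empty or a word of the following type.

- **Type M.** Its first particle is alive at s, and it is dead by s′.

If a skip occurs at s′, then the pointer died in the last cell, so this word is nonempty and of a more special type.

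- **Type M\*.** It is of type M and is not dead by s′⁻.

Each particle skipped at s′, together with the dead block that follows it, forms a word of a third type.

- **Type K.** Its first particle is the only one alive at s′.

In every case the particle following the word is alive at s′. So its velocity exceeds the slope φ_{s′} of the word.

Fix t ∈ 𝒟 and grid points in [t,2t]. For each type define a kernel on velocities by
$$(b,db')\ \mapsto\ \mu(db')\sum_{n\ge1}g_t(n)\,P\big(\omega_n\text{ has that type},\ \varphi_{s'}(\omega_n)<b'\ \big|\ v_0=b\big).$$
Denote these kernels by M_{s,s′}, M\*_{s,s′} and K_{s′}, with M_{s,s} = 0.

**Bounding the kernels.** Put
$$G_{s,b}(z)=\sum_{n\ge0}z^nP\big(\omega_n\text{ dead by }s,\ \varphi_s<b\big),\qquad\lambda_s(db)=G_{s,b}(1)\,\mu(db).$$
Theorem 5 with ψ = 0 gives G_{s,b} = exp F_{s,b}, where
$$F_{s,b}(z)=\sum_k\frac{z^k}kP\big(k\text{-ring dead by }s,\ \Phi_{k,s}<b\big).$$

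For a series with nonnegative coefficients, write ‖Σc_nzⁿ‖ = Σg_t(n)c_n. This norm is submultiplicative. We have three bounds.

1. ‖G_{s,b}‖ ≤ Θ_tG_{s,b}(1). This holds because G_{s,b}/G_{s,b}(1) generates a compound Poisson law stochastically dominated by X_t.

2. Coefficientwise, G_{s,b}−G_{s⁻,b} ≤ (F_{s,b}−F_{s⁻,b})G_{s,b}. So its norm is at most a_sG_{s,b}(1), where
$$a_s=\Theta_t\sum_k\frac{g_t(k)}k\big(\rho_k(s)-\rho_k(s^-)\big).$$
By Lemma 11, the sum of a_s over grid points in (t,2t] is at most L².

3. Take ψ ≡ y in (4) and extract the coefficient of y. The series of words with exactly one particle alive at s and slope less than b is coefficientwise at most G_{s,b}(z)Σ_k z^kρ′_k(s)/k. By Lemma 11, its norm is at most L²G_{s,b}(1).

Now take a word that is dead by s and has slope less than b. Append a word whose first particle has velocity b and is alive at s. That particle's trajectory separates the two words, so they do not interact. If the appended word has slope less than b′, so does the concatenation. The junction can be recovered as the first particle alive at s, so concatenation is injective.

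Bounds 1–3 therefore give
$$\lambda_s(I+M_{s,s'})\le\Theta_t\lambda_{s'},\qquad\lambda_sM^*_{s,s'}\le a_{s'}\lambda_{s'},\qquad\lambda_sK_s\le L^2\lambda_s .\tag{12}$$
In the first inequality, the identity kernel I accounts for the words already dead by s.

**Summing over histories.** Let Y_s = Σ_{j≥1}(L^{−5}K_s)^j. Then λ_sY_s ≤ 2L^{−3}λ_s. Summing over the possible skip times in (t,2t] gives the kernel
$$B_t=\sum_{r\ge0}\ \sum_{t=s_0<s_1<\dots<s_r\le2t}\Big(\prod_{i=1}^rM^*_{s_{i-1},s_i}Y_{s_i}\Big)\big(I+M_{s_r,2t}\big).$$
By (12),
$$\lambda_tB_t\le\Theta_t(1-2/L)^{-1}\lambda_{2t}.$$

At time t₀, the initial dead word and the initial skips contribute a measure at most
$$\Theta_{t_0}\lambda_{t_0}(I+Y_{t_0})\le2L^2\lambda_{t_0}.$$

Every outcome in 𝒢 cuts the particles 1,…,N_T−1 into words as described. By submultiplicativity, W is at most the product of their weights. Each word's conditions involve only its own velocities and the first velocity after it. A union bound over all cuttings therefore gives
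$$E[L^{-5\nu}W;\mathcal G]\le2L^2(1-2/L)^{-m}\Big(\prod_{t\in\mathcal D}\Theta_t\Big)\lambda_T(\mathbb R).$$
We have m ≤ L. By Lemma 11, the product is at most T^{1/2}, and λ_T(ℝ) ≤ exp(Σ_kρ_k(T)/k) ≤ T². The lemma follows. ∎

Combine (11) with Lemmas 12 and 13, and let the mesh tend to 0:
$$P(\mathcal E)\le T^{-A-1}+L^{10Aj_0}\,T^{3-p/2}\le T^{-A-1}+T^{3+21A^2-25A^2}\le T^{-A}.$$
This proves Proposition 7. ∎

## 6. Proofs of the main theorems

**Proof of Theorem 2.** Choose a large power T₀ of 4, and put u₀ = (log T₀)^{3/2}. By (2), S₁(u₀) ≤ T₀^{−100}, so H(u₀,T₀) holds. Define
$$T_{i+1}=T_i^2,\qquad u_{i+1}=u_i\Big(1+\frac2{(\log\log T_i)^2}\Big).$$
Then u_i ≤ (log T_i)^{3/2} for all i.

Assume H(u_i,T_i). Proposition 7 with A = 200 gives S_{T_i}(u_{i+1}) ≤ T_{i+1}^{−100}. By monotonicity, H(u_{i+1},T_{i+1}) holds.

Since log log T_i grows linearly in i, the u_i increase to a finite limit u_∞ that depends only on κ. Thus H(u_∞,T) holds for every T. Put u_* = 2u_∞. Proposition 7 with u = u_∞ and arbitrary A gives S_t(u_*) = O(t^{−A}).

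Now let w ≥ u_*, and suppose the half-line system meets the line x = −ws. Let k+1 be the first particle to do so. Its velocity is less than −w. The particles 1,…,k have annihilated among themselves while avoiding its line. Applying (3) to the reflected law,
$$1-S_\infty(-w)\le\mu((-\infty,-w))\sum_{k\ge0}r_k^{\rm refl}(u_\infty)\le C\mu((-\infty,-w)).\qquad∎$$

**Proof of Theorem 1.** A bullet fired at time i with speed s_i reaches distance y at time i+y/s_i. Read y as time and put v_i = 1/s_i.

The ballistic annihilation diagram is a family of segments that meet only in pairs, at their endpoints. By induction over collisions in chronological order, it is also the diagram of the bullet process. So a first bullet of speed s travels beyond distance t with probability S_t(1/s).

(a) For uniform speeds, v has density v^{−2} on (1,∞). This law belongs to 𝓕₁₀₀. Theorem 2 gives s_c ≥ 1/u_*, together with the statement about moments.

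(b) Here v = U+ξ, where ξ is standard Cauchy conditioned on ξ > 1−U. Adding a constant to all velocities does not change the collisions. For U ≥ 1, the law of ξ belongs to 𝓕₂₀₀ and satisfies P(ξ < −w) ≤ 1/w.

Take C₀ = max(u_*,2C), with the constants of Theorem 2. A first bullet with 1/s ≥ U+C₀ dies almost surely. One with 1/s ≤ U−C₀ survives with probability at least ½. ∎
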